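# Deciding whether a high-dimensional link is slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** A link of $n$-spheres in $S^{n+2}$ is slice if its components bound disjoint locally flat discs in the ball. We show that for $n\ge 2$ there is an algorithm which decides whether a link is slice. For odd $n$, the algorithms of Levine and Sheiham apply to knots and to boundary sliceness of boundary links. The main step is a procedure which recognizes metabolic linking forms over the group algebra of a parafree group.

## Introduction

An *$n$-link* is a locally flat PL submanifold $L\subset S^{n+2}$ consisting of $m$ ordered oriented $n$-spheres. It is *slice* if these spheres bound disjoint locally flat discs in $B^{n+3}$. Can one tell, from a triangulation, whether a link is slice?

For $n\ge3$ no algorithm recognizes the trivial knot [NW]. Sliceness behaves better. Knots of even dimension are slice [Ke], and Levine's invariants decide the question for knots of odd dimension $n\ge3$ [Le1, Le2]. Cappell and Shaneson [CS2] and Ko [Ko] extended Levine's reduction to algebra to boundary links, whose components bound disjoint Seifert manifolds. The resulting algebraic problem was solved by Sheiham.

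**Theorem** (Sheiham [Sh]). *There is an algorithm which decides whether a boundary link of odd dimension $n\ge3$, given with its Seifert manifolds, is boundary slice.*

This does not answer our question. A boundary slicing is a slicing which extends over the Seifert manifolds, and this is a priori a stronger requirement (see [Le3]). Moreover, most of the theory does not apply to a general link, which need not be concordant to a boundary link [CO]. For general links one has Le Dimet's surgery sequence [LD], whose terms involve an infinitely generated closure of the free group. The computation of link cobordism is listed as an open problem in [LO] and [Sh, Chapter 1].

Recently, Ionin, Ivanov, Kuzminskiy and Mikhailov obtained a structure theorem for parafree groups, and used it to settle the even dimensions.

**Theorem** (Ionin–Ivanov–Kuzminskiy–Mikhailov [IIKM, Theorem F]). *Every link of even dimension $n\ge2$ is slice.*

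In this paper we treat the odd dimensions, and obtain the following result.

**Theorem.** *There is an algorithm which, given a triangulation of $S^{n+2}$ with $n\ge2$ and an $n$-link $L$ as a subcomplex, decides whether $L$ is slice.*

The proof relies on the structure theorem of the preprint [IIKM], stated below as Theorem 1.1. The obstruction to slicing $L$ is a linking form over $\mathbb QG$, where $G$ is the link group modulo the intersection of its lower central series. When $G$ is free, Seifert manifolds turn such a form into finite-dimensional linear algebra. In general we replace them by an acylindrical action of a finite-index subgroup of $G$ on a tree. This yields a finite certificate for a form to be anisotropic.

Section 1 collects the results that we quote. In Section 2 we study link modules by means of the tree. Section 3 reduces sliceness to the existence of a Lagrangian, and Section 4 describes the algorithm.

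## 1. Parafree groups and link modules

Let $F$ be the free group of rank $m$. By a *parafree group* we mean a finitely generated residually nilpotent group $G$, together with a map $F\to G$ inducing isomorphisms on all lower central quotients.

Let $\pi$ be the group of an $n$-link with $n\ge2$, or of a system of slice discs. Then $H_1(\pi)=\mathbb Z^m$ and $H_2(\pi)=0$. By Stallings' theorem [St], a choice of meridians makes $\pi/\gamma_\omega\pi$ a parafree group, where $\gamma_\omega\pi=\bigcap_i\gamma_i\pi$.

**Theorem 1.1** ([IIKM, Theorems B and E]). *Let $\pi$ be a finitely generated group with the lower central quotients of $F$, and let $G=\pi/\gamma_\omega\pi$.*

1. *The subgroup $\gamma_\omega\pi$ is finitely normally generated, and $[\pi,\gamma_\omega\pi]=\gamma_\omega\pi$.*
2. *The group $G$ has a finite classifying space, and $H_j(G)=0$ for $j\ge2$.*
3. *It is hyperbolic, locally quasiconvex and virtually compact special.*
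4. *It has a normal subgroup of $2$-power index of the form $K\rtimes\mathbb Z$ with $K$ free.*

Unless stated otherwise, modules are left modules and matrices act on the right of row vectors. Let $k$ be a field and $G$ a parafree group. A *link matrix* is a square matrix $A$ over $kG$ whose augmentation is invertible. Its cokernel $kG^r/kG^rA$ is a *link module*.

We shall need four groups of known facts. In them, $U$ denotes a subgroup of finite index in $G$.

**Power series.** The group $G$ is residually torsion-free nilpotent, hence bi-orderable and residually $p$ for every prime $p$. The ring $\mathbb ZG$ embeds in its completion $\mathbb Z\langle\langle X\rangle\rangle$ at the augmentation ideal, and the same holds modulo every prime. Thus in $\Lambda=\mathbb Q\langle\langle X\rangle\rangle$ we have
$$\mathbb QG\cap\mathbb Z\langle\langle X\rangle\rangle=\mathbb ZG.\tag{1}$$
Link matrices over $\mathbb QG$ are invertible over $\Lambda$.

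**Projective modules and $L$-groups.** Since $U$ is torsion-free and hyperbolic, finitely generated projective modules over $kU$ or $\mathbb ZU$ are stably free [BLR], and the assembly map in $L$-theory is an isomorphism [BL]. By Theorem 1.1(2), it follows that $L_{2j}(\mathbb ZG)=L_{2j}(\mathbb Z)$.

**Division rings.** For $K\le G$, the algebra $kK$ has a Hughes-free division ring of fractions $\mathcal D_K\subset\mathcal D_G$. The rank of a matrix over $\mathcal D_U$ is at least its rank under any homomorphism from $kU$ to a division ring. It is attained over the Ore field of some torsion-free nilpotent quotient of $U$ [Ja].

We have $\mathcal D_G=\mathcal D_U\otimes_{kU}kG$ [Gr]. So a link matrix, viewed as a matrix over $kU$ by restriction of scalars, is invertible over $\mathcal D_U$. If $K$ is free, then submodules of free $kK$-modules are free and $\mathcal D_K$ is a universal localization of $kK$. In particular $\operatorname{Tor}_1^{kK}(\mathcal D_K,\mathcal D_K)=0$ [Lw, Sc].

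**Novikov rings.** Given an epimorphism $\psi\colon U\to\mathbb Z$, put $R=kU$. The Novikov ring $\widehat R$ consists of the series $\sum a_gg$ which, for each $c$, have finitely many terms with $\psi(g)\le c$. It lies in a Malcev–Neumann division ring. We call an $R$-module *tame* if it is the cokernel of a square matrix which is invertible over $\widehat R$.

By a theorem of Kielak [Ki, Theorem 5.2], extended to all fields by Fisher [Fi], a finite free complex over a finitely generated RFRS group which is acyclic over the Hughes-free division ring is acyclic over a Novikov ring of some finite-index subgroup. Our group $G$ is virtually RFRS by Theorem 1.1(3). Hence *any finite set of link matrices becomes invertible over $\widehat R$ for some pair $(U,\psi)$.*

## 2. Cutting link modules along a tree

Fix $(U,\psi)$ as above. Choose a finite presentation of $U$ with generators $t,x_1,x_2,\dots$, where $\psi(t)=1$ and $\psi(x_i)=0$. Up to conjugation, the relators are words in the $t^jx_it^{-j}$ with $0\le j\le j_0$. These elements generate the vertex group $U_o$ of an HNN splitting of $U$ with stable letter $t$ and finitely generated edge group [BS].

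Let $T$ be its Bass–Serre tree, and $o$ the vertex fixed by $U_o$. Note that $|\psi(g)|\le d(o,go)$. The edge group is quasiconvex, so it has finite height [GMRS]. As $U$ is torsion-free, there is an $\ell$ such that segments of length $\ell$ in $T$ have trivial pointwise stabilizer.

For an oriented edge $e$, let $\chi_e$ be the operator on $\widehat R^r$ which keeps the terms $g$ such that $e$ points towards $go$, and deletes the others. Clearly $g\chi_eg^{-1}=\chi_{ge}$. If $A$ is a matrix over $R$, the series $\chi_e(uA)-(\chi_eu)A$ only involves elements $g$ with $go$ at bounded distance from $e$. The map $\psi$ is bounded on these, so the series is finite.

A tame module $M=R^r/R^rA$ is identified, by $z\mapsto zA^{-1}$, with the kernel of $A$ on $(\widehat R/R)^r$. Therefore the $\chi_e$ act on $M$. A homomorphism of tame modules is given by matrices with $AD=D'A'$, and under this identification it is right multiplication by $D'$. So *homomorphisms of tame modules commute with the $\chi_e$*. For free groups, such operators go back to Farber [Fa].

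Call an edge *outward of radius $\rho$* if it points away from $o$ and its origin is at distance $\rho$ from $o$.

**Lemma 2.1.** *Let $A$ be a matrix over $R$, invertible over $\widehat R$. There are a constant $c$ and a finite-dimensional subspace $\widetilde V\subset R^r$ with the following property.*

*Let $Z\subset R^r$ be finite-dimensional, and let $\rho$ be sufficiently large. Then $\chi_e(ZA^{-1})=0$ for all outward edges $e$ of radius $\rho$ outside a finite set $\mathcal E$. For $e\in\mathcal E$, there are $g_e\in U$ and a linear map $\Theta_e\colon Z\to\widetilde V$ such that*
$$\chi_e(zA^{-1})=g_e\,(\Theta_ez)A^{-1},\qquad \psi(g_e)>0,\qquad d(g_eo,e)\le c.$$

*Proof.* Truncating $A^{-1}$ gives a matrix $A_0$ over $R$ such that $\psi\ge1$ on the support of $Q=1-AA_0$. Then $A^{-1}=A_0\sum_jQ^j$. Let $c$ bound $d(o,so)$ for $s$ in the supports of $A$ and $Q$. Each $g$ in the support of $ZA^{-1}$ is the end of a sequence
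$$g_0,g_1,\dots,g_j=g,\qquad g_0\in\operatorname{supp}(ZA_0),\quad g_i^{-1}g_{i+1}\in\operatorname{supp}Q.$$

Let $T_0$ be the finite subtree spanned by the vertices $w^{-1}o$, where $w$ is a product of at most $\ell+3c$ elements of $\operatorname{supp}Q$. Let $\Sigma$ be the set of elements of $U$ which carry some oriented segment of length $\ell$ of $T_0$ into $T_0$. It is finite by the choice of $\ell$. Define $\widetilde V$ to be the space of vectors supported in $\Sigma\cdot\operatorname{supp}A$.

Take $\rho$ so large that $\chi_eZ=0$ for all outward edges of radius $\rho$. For $z\in Z$, the vector $\chi_e(zA^{-1})A$ then only involves products $ga$ such that $g\in\operatorname{supp}(ZA^{-1})$, $a\in\operatorname{supp}A$, and $e$ separates $go$ from $gao$. Say that such a $g$ is *adjacent* to $e$. Then $go$ is within $c$ of the origin of $e$, and $\psi(g)\le\rho+c$. Hence the set $\mathcal E$ of edges having an adjacent element is finite, and $\chi_e(ZA^{-1})=0$ for the other edges. Choose $g_e$ adjacent to $e\in\mathcal E$. Only finitely many elements of $\operatorname{supp}(ZA^{-1})$ have $\psi\le0$, so $\psi(g_e)>0$ if $\rho$ is large.

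Let $\gamma$ be the segment of length $\ell$ on the geodesic from $o$ to $e$ which ends at distance $c$ from the origin of $e$. Let $g$ be adjacent to $e$, with a sequence $(g_i)$ as above. For large $\rho$, each edge of $\gamma$ separates $g_0o$ from $go$, so it lies in some $[g_io,g_{i+1}o]$. For this $i$,
$$j-i\le\psi(g)-\psi(g_i)\le d(g_io,go)\le\ell+3c.$$
Thus $g^{-1}\gamma\subset T_0$. The same holds for $g_e$, so $g_e^{-1}g\in\Sigma$. We may therefore set $\Theta_ez=g_e^{-1}\chi_e(zA^{-1})A$. ∎

Let $V$ be the image of $\widetilde V$ in $M=R^r/R^rA$. Only finitely many terms of a series lie over a given ball of $T$. So for $x\in M$ and $\rho$ large, we get
$$x=\sum_{e\in\mathcal E}\chi_ex,\qquad \chi_ex\in g_eV.\tag{2}$$
We call a submodule *invariant* if it is preserved by all the $\chi_e$.

**Proposition 2.2.** *An invariant submodule $N$ of a tame module $M$ is generated by $N\cap V$. Both $N$ and $M/N$ are tame.*

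*Proof.* The first assertion follows from (2). Since $\psi(g_e)>0$, formula (2) also expresses a basis of $N\cap V$ in terms of itself through a matrix supported in $\psi>0$. Hence $\widehat R\otimes_RN=0$.

The module $\overline M=M/N$ is the direct sum of the $\chi_e\overline M$, over the outward edges of radius $\ell$. The group $U_o$ permutes these edges freely. So $\overline M$ is free over the vertex and edge groups of $T$. Tensoring the cellular chain complex of $T$ with $\overline M$ gives a free $R$-resolution of $\overline M$ of length one.

The preimage $P\subset R^r$ of $N$ is thus finitely generated and projective. Consider the maps $\widehat R\otimes R^rA\to\widehat R\otimes P\to\widehat R^r$. The first is onto and the composite is bijective, so $P$ is stably free of rank $r$. After adding an identity block to $A$, we have $P=R^rA_2$ and $A=A_1A_2$ with square factors. These are invertible over $\widehat R$, and they present $N$ and $M/N$. ∎

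**Corollary 2.3.**

1. *Let $M$ be a link module over $kG$ whose link matrix $A$ is invertible over $\widehat R$. A $kG$-submodule $N$ is a link module if and only if it is invariant. In this case $N$ and $M/N$ are presented by the factors of a stable factorization $A=A_1A_2$ into link matrices.*
2. *Link modules form an abelian category of finite length, closed under extensions. So do tame modules.*
3. *If $C$ is a finite free $kG$-complex and $k\otimes_{kG}C$ is acyclic, then its homology modules are link modules. If $C$ is a finite free $R$-complex and $\widehat R\otimes_RC$ is acyclic, then they are tame.*

*Proof.* Let $N$ be invariant. The projective dimension of $M/N$ over $kG$ is finite, so it equals its projective dimension over $kU$. The last paragraph of the previous proof now applies over $kG$, and gives $A=A_1A_2$. Both factors have invertible augmentation.

Conversely, let $N$ be a link module. For some other pair $(U',\psi')$ both $N$ and $M$ are tame, so $N$ is invariant for that pair, and we get a factorization $A=A_1A_2$. Then $A_1$ is invertible over $\widehat R$. So $N$ is tame, hence invariant, for $(U,\psi)$. This proves (1).

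Kernels and images of homomorphisms are invariant, and the length of $M$ is at most $\dim V$. Extensions have block triangular presentations. This proves (2).

For (3) we use a standard reduction (compare [Vo]). Suppose that $C$ lies in degrees $0,\dots,d$. The case $d\le1$ is clear. Otherwise choose $s\colon C_0\to C_1$ such that $\partial s$ is invertible over $k$, respectively over $\widehat R$; in the second case, truncate a splitting. The complex $\partial s\colon C_0\to C_0$ maps to $C$, and the cone is equivalent to a finite free complex in degrees $1,\dots,d$. We conclude by induction and (2). ∎

Let us now take $k=\mathbb Q$, with the involution $g\mapsto g^{-1}$ on $\mathbb QG$. The functor
$$M^\vee=\operatorname{Ext}^1(M,\mathbb QG)=\operatorname{Hom}(M,\Lambda/\mathbb QG)$$
is an exact duality on link modules. A link matrix $H=\epsilon H^*$, with $\epsilon=\pm1$, defines a nonsingular *linking form* $B(H)$ on its cokernel by
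$$(z,z')\longmapsto zH^{-1}z'^{\,*}\in\Lambda/\mathbb QG.$$
A link submodule $N$ is *isotropic* if $N\subset N^\perp$, and a *Lagrangian* if $N=N^\perp$. A form is *metabolic* if it has a Lagrangian, and *anisotropic* if it has no nonzero isotropic link submodule.

By Corollary 2.3, Hermitian dévissage applies [QSS, Sh]. If $N$ is isotropic, then $B$ is metabolic if and only if $N^\perp/N$ is. In particular, if $B\oplus-B'$ is metabolic, then $B$ is metabolic if and only if $B'$ is. The module underlying an anisotropic form is semisimple.

To *stabilize* $H$ is to add to it copies of $\left(\begin{smallmatrix}0&1\\ \epsilon&0\end{smallmatrix}\right)$. This does not change $B(H)$.

**Lemma 2.4.** *The forms $N^\perp/N$, for $N\subset B(H)$ isotropic, are the forms $B(H_1)$ such that, after stabilization,*
$$H=CH_1C^*\tag{3}$$
*with $C$ and $H_1$ square matrices over $\mathbb QG$. In particular, $B(H)$ is metabolic if and only if (3) holds with $H_1$ invertible over $\mathbb QG$.*

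*Proof.* Given (3), the rows of $H_1C^*$ generate an isotropic link submodule $N$. The rows of $C^*$ generate $N^\perp$, and $N^\perp/N=B(H_1)$.

Conversely, let $N$ be isotropic. By Corollary 2.3(1), after stabilization $H=CA$, where the rows of $A$ generate $N$. The matrix $H_1=\epsilon AH^{-1}A^*$ has entries in $\mathbb QG$. From $A^*C^*=\epsilon H$ we get $A=H_1C^*$, which gives (3). ∎

The exterior of a system of slice discs may have a larger parafree quotient than the link. We show that this creates no new Lagrangians. As in Cimasoni's treatment of Bing doubling [Ci], the method is to control the subobjects in the image of a functor.

**Proposition 2.5.** *Let $G\subset G'$ be parafree groups with the same map from $F$, and let $M$ be a link module over $\mathbb QG$. Every link submodule of $M'=\mathbb QG'\otimes_{\mathbb QG}M$ is induced from a link submodule of $M$. Consequently, a linking form over $\mathbb QG$ which becomes metabolic over $\mathbb QG'$ is metabolic.*

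*Proof.* We begin with a property of the two groups.

**Claim.** *No nontrivial element of $G'$ fixes two points of $G'/G$.*

For a prime $p$, consider
$$I_p=\ker(\mathbb F_p[G'/G]\to\mathbb F_p)=H_1(G',G;\mathbb F_pG').$$
This is a link module by Theorem 1.1(2) and Corollary 2.3(3). Let $A$ be a link matrix for it. Let $u\ne1$ in $G'$. Its centralizer $C$ is infinite cyclic and closed in the pro-$p$ topology. So $\mathbb F_p[C\backslash G']$ embeds in a product of finite modules on which $G'$ acts through $p$-groups. The matrix $A$ acts bijectively on vectors over each of these. Hence it acts injectively on $\mathbb F_p[C\backslash G']^r$, and
$$I_p^{\,C}\cong H_1(C;I_p)=0.$$

Suppose that $u$ fixes two cosets. Their $C$-orbits are finite. If one orbit has cardinality divisible by a prime $p$, its sum is a nonzero element of $I_p^{\,C}$. Otherwise $C$ fixes both cosets, and their difference is such an element. This proves the claim.

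Now let $A$ be a link matrix for $M$, and choose $(U,\psi)$ in $G'$ for which $A$ is invertible over $\widehat R$. Using coset representatives for $U$, we regard the series in Lemma 2.1 as series on $G'$. We have $M'=\bigoplus yM$, over $yG\in G'/G$. If $z$ is supported in a coset $yG$, then so is $zA^{-1}$. Indeed, its restriction to $yG$ solves the same equation $uA=z$.

Let $z$ and $z'$ be supported in distinct cosets. We show that for large $\rho$, no outward edge $e$ of radius $\rho$ has both $\chi_e(zA^{-1})\ne0$ and $\chi_e(z'A^{-1})\neq0$. Apply Lemma 2.1 to the span of $z$ and $z'$. For such an edge, the nonzero vectors $g_e\Theta_ez$ and $g_e\Theta_ez'$ are supported in the two cosets. So these cosets contain elements $g_e\omega$ and $g_e\omega'$, with $\omega,\omega'$ in a fixed finite set. If this happened for arbitrarily large $\rho$, two distinct elements $g_e,g_f$ would give the same pair $(\omega,\omega')$. Then $g_eg_f^{-1}$ would fix both cosets, contrary to the claim.

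It follows from (2) that the components in the $yM$ of any $x\in M'$ are sums of elements $\chi_ex$. A link submodule $N'\subset M'$ is invariant, so it contains the components of its elements. Thus it is induced from $N=N'\cap M$.

By faithful flatness and Shapiro's lemma, $N$ is finitely presented, has projective dimension at most one, and satisfies $H_*(G;N)=0$. Since projectives are stably free, $N$ is a link module. Finally, induction is faithful, exact and compatible with duality. So $N$ is a Lagrangian if $N'$ is. ∎

## 3. Sliceness and the linking form

Let $L$ be a $(2q-1)$-link with $q\ge2$. Let $\pi$ be its group, $G=\pi/\gamma_\omega\pi$ and $\epsilon=(-1)^{q+1}$. Surgery on $L$ gives a closed $(2q+1)$-manifold $Y_L$ with fundamental group $\pi$. Its homology vanishes in degrees $2,\dots,2q-1$. Let $\Gamma\subset Y_L$ be a bouquet of meridians.

Let $G'\supset G$ be as in Proposition 2.5. A *filling of $L$ over $G'$* consists of:

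- a compact oriented PL manifold $W$ with $\partial W=Y_L$ and $H_j(W,\Gamma;\mathbb Q)=0$ for $j\le q$;
- a homomorphism $\pi_1W\to G'$ extending $\pi\to G$;
- classes $x_1,\dots,x_r\in H_{q+1}(W;\mathbb QG')$ which project to a basis of $H_{q+1}(W;\mathbb Q)$.

The equivariant intersection numbers $\lambda(x_i,x_j)$ form an $\epsilon$-hermitian link matrix, which we call the *matrix of the filling*.

**Theorem 3.1.** *Suppose that each component of $L$ is a slice knot. Then $L$ has a filling over $G$. If $H$ is the matrix of any such filling, then $L$ is slice if and only if $B(H)$ is metabolic.*

We first prove two lemmas.

**Lemma 3.2.** *If $H'$ and $H''$ are the matrices of two fillings over $G'$, then $B(H')\oplus-B(H'')$ is metabolic.*

*Proof.* Glue the two fillings to obtain a closed manifold $\widehat W$. It carries classes $x=(x_i)$ with intersection matrix $H=H'\oplus-H''$, and they project to a basis of $H_{q+1}(\widehat W;\mathbb Q)$. Let $\Gamma_+,\Gamma_-\subset\widehat W$ be disjoint copies of $\Gamma$. Let $C$ be the $\mathbb QG'$-chain complex of the exterior of $\Gamma_-$, relative to $\Gamma_+$.

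Since $q\ge2$, general position and duality identify both $H_{q+1}(C)$ and $H^{q+1}(C)$ with $\mathcal H=H_{q+1}(\widehat W;\mathbb QG')$. They also show that $\mathbb Q\otimes C$ has homology only in degree $q+1$. So the cone $C'$ of the chain map $\mathbb QG'^{\,r}\to C$ defined by $x$ becomes acyclic after augmentation, and hence over $\Lambda$. By Corollary 2.3, its homology modules are link modules.

The map $y\mapsto\lambda(y,x)$ induces a homomorphism from $H_{q+1}(C')=\mathcal H/\langle x_i\rangle$ to $B(H)$. Let $N$ be its image. By the exact sequence
$$H^{q+1}(C)\to\mathbb QG'^{\,r}\to H^{q+2}(C'),$$
a vector $z$ represents an element of $N$ exactly when it dies in $H^{q+2}(C')$. We have $\operatorname{Ext}^j(M,\Lambda/\mathbb QG')=0$ for link modules $M$ and $j\ge1$. Therefore
$$H^{q+2}(C')\cong H^{q+1}(C';\Lambda/\mathbb QG')\cong\operatorname{Hom}(H_{q+1}(C'),\Lambda/\mathbb QG').$$
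Over $\Lambda$, the $x_i$ form a basis of the homology of $C$, and $y=\lambda(y,x)H^{-1}x$. So the image of $z$ is, up to sign, the map $y\mapsto\lambda(y,x)H^{-1}z^*$. This vanishes exactly when $z\in N^\perp$. Hence $N=N^\perp$. ∎

**Lemma 3.3.** *Let $H$ be an $\epsilon$-hermitian matrix over $\mathbb ZG$ with unimodular augmentation. If $B(H)$ is metabolic, then (3) holds over $\mathbb ZG$, after stabilization, with $H_1$ invertible over $\mathbb ZG$.*

*Proof.* Take a factorization (3) over $\mathbb QG$ with $H_1$ invertible. Rescale it so that $C$ is integral, and choose an integer $d>0$ with $dH_1$ integral. Put
$$P=\mathbb ZG^r\cap\mathbb QG^rC^*,\qquad\beta(z)=zH^{-1}C.$$
In any division ring containing the group algebra, $z=\beta(z)H_1C^*$ and $\beta(wC^*)=wH_1^{-1}$. The same identities hold in $\Lambda$. Since $H^{-1}$ has entries in $\mathbb Z\langle\langle X\rangle\rangle$, formula (1) gives $\beta(P)\subset\mathbb ZG^r$. Hence
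$$dP\subset\mathbb ZG^rC^*\subset P.\tag{4}$$

**Claim.** *For each prime $p$, the $\mathbb F_pG$-module $P/pP$ is finitely generated and projective.*

Choose $(U,\psi)$ such that $H$ is invertible over the Novikov ring with coefficients in $\mathbb F_p$, and hence with coefficients in every $\mathbb Z/p^j$. The inverse limit of these rings lies in a division ring of characteristic zero. To obtain one, take the inverse limit of the corresponding Malcev–Neumann rings and invert $p$. We may therefore compute $\beta$ with Novikov series.

Let $p^{j-1}$ be the largest power of $p$ dividing $d$. Let $P_j$ be the set of $z\in(\mathbb Z/p^j)G^r$ for which the series $\beta(z)$ is finite. Then $P$ and $P_j$ have the same image in $\mathbb F_pG^r$. One inclusion is clear. For the other, suppose that $\beta(z)\equiv w$ modulo $p^j$, with $z,w\in\mathbb ZG^r$. Then $dz-p^jz'=w(dH_1)C^*$ for some $z'\in\mathbb ZG^r$. Dividing by $p^{j-1}$, we see that a unit multiple of $z$ is congruent modulo $p$ to an element of $P$.

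The operators $\chi_e$ are defined in the same way over $\mathbb Z/p^j$, and they commute with right multiplication by $C$ modulo finite series. So they preserve the image of $P_j$ in the cokernel of $H$. Therefore the image of $P$ in $\mathbb F_pG^r/\mathbb F_pG^rH$ is an invariant $\mathbb F_pG$-submodule. Its preimage in $\mathbb F_pG^r$ is $P/pP$, and the claim follows from Corollary 2.3(1).

By the claim and (4), $P$ is finitely generated. It is $\mathbb Z$-torsion-free, and $P\otimes\mathbb Q$ and all the $P/pP$ are flat. So $P$ is flat over $\mathbb ZG$. A finitely generated flat module over a subring of a division ring is projective [Jø]. After further stabilization, $P$ is thus free of rank $r$.

Change the factorization (3) so that the rows of $C^*$ form a basis of $P$. The rows of $H$ lie in $P$, so $C$ has unimodular augmentation. Now (1) shows that $H_1=C^{-1}H(C^*)^{-1}$ and its inverse are integral. ∎

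*Proof of Theorem 3.1.* We follow the surgery programme of [CS2, LD]. Let $Z_L$ be the union of $B^{2q+2}$ and $2q$-handles attached along $L$, so that $\partial Z_L=Y_L$. The core of the $i$th handle and a slice disc for the $i$th component form a sphere $S_i$ with trivial normal bundle. As $Z_L\simeq\bigvee S_i$, there is a stable PL framing of $Z_L$ whose restriction to each $S_i\times D^2$ extends over $D^{2q+1}\times D^2$.

Surgery on $S_i$ then gives a framed null-bordism of the map $Y_L\to S^1$ dual to the $i$th meridian. By Theorem 1.1(2), the map $\Gamma\to BG$ is a homology equivalence. So the $m$ maps $BG\to S^1$ together detect the framed bordism of $BG$. It follows that $Y_L\to BG$ bounds a framed manifold $W\to BG$.

The pair $(BG,Y_L)$ satisfies Poincaré duality with integer coefficients, and $(W,Y_L)\to(BG,Y_L)$ is a normal map of degree one. After surgery below the middle dimension, $W$ becomes a filling over $G$, with the $x_i$ in the integral surgery kernel. Its matrix $H$, with the self-intersection function $\mu$, represents the Cappell–Shaneson obstruction
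$$\sigma\in\Gamma_{2q+2}(\mathbb ZG\to\mathbb Z).$$
If $\sigma=0$, then $W$ can be changed by interior surgeries to a manifold $W'$ such that $W'\to BG$ is an isomorphism on $\pi_1$ and on integral homology [CS1, Theorem 1.7]. By Lemma 3.2, it is enough to prove the theorem for this filling.

Suppose that $L$ is slice, and let $G'$ be the parafree quotient of the group of the slice discs. The map $G\to G'$ is an isomorphism on lower central quotients, so it is injective. The exterior of the discs is a filling over $G'$ with empty matrix. By Lemma 3.2, $B(H)$ is metabolic over $G'$. By Proposition 2.5, it is metabolic.

Conversely, suppose that $B(H)$ is metabolic, and write $H=CH_1C^*$ as in Lemma 3.3. Since $G$ has no element of order two, the quadratic refinements of a form over $\mathbb ZG$ correspond bijectively to those of its augmentation. The augmentation of $C$ is unimodular, so $H_1$ has a refinement $\mu_1$ which pulls back to $\mu$ under $C$. The graph of $C$ shows that $(H,\mu)$ and $(H_1,\mu_1)$ have the same class in the $\Gamma$-group. Hence $\sigma$ comes from $L_{2q+2}(\mathbb ZG)=L_{2q+2}(\mathbb Z)$.

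We make $\sigma$ vanish by boundary connected sum with Milnor or Kervaire plumbings, whose boundaries are PL spheres. This gives $W'$ as above. Attach $2$-handles to $W'$ along the meridians, undoing the surgery on $L$. The meridians normally generate $G$, so the result is contractible with boundary $S^{2q+1}$. It is therefore a PL ball, and the cocores of the handles are slice discs for $L$. ∎

## 4. The algorithm

By Lemma 2.4, a metabolic form can be recognized by a search. The difficulty is to certify that a form is not metabolic.

**Theorem 4.1.** *There is an algorithm which, given a finite presentation of a parafree group $G$ and an $\epsilon$-hermitian link matrix $H$ over $\mathbb QG$, decides whether $B(H)$ is metabolic.*

The proof rests on the next two lemmas.

**Lemma 4.2.** *Given a finite presentation of $G$ and a link matrix $A$ over $\mathbb QG$ with cokernel $M$, one can compute a pair $(U,\psi)$, the operators $\chi_e$, and a space $V$ as in Section 2. One can also compute all $\mathbb Q$-linear relations among any finite set of elements of $M$.*

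*Proof.* Search for $U$, $\psi$ and $A_0$ such that $\psi\ge1$ on the support of $1-AA_0$. The splitting of $U$ is read off from a presentation.

In a locally quasiconvex hyperbolic group, one can compute an automaton accepting the geodesic words which represent elements of a given finitely generated subgroup [KMW]. By biautomaticity, the same holds for the sets $aU_ob$. So we can compute in $T$. The set of elements carrying one oriented segment onto another is an intersection of two sets of the form $aU_ob$. We can therefore decide whether the set $\Sigma$ in the proof of Lemma 2.1 is finite, and list it if it is. That proof uses $\ell$ only through the finiteness of $\Sigma$, so we try $\ell=1,2,\dots$ until we succeed.

For a given $Z$, we can then find a suitable $\rho$ and compute the $g_e$ and $\Theta_e$. Indeed, they depend only on terms of $ZA^{-1}$ of bounded $\psi$-degree. For the same reason, we can compute $\chi_e(zA^{-1})A$ for any edge $e$.

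Now take $Z=\widetilde V$, so that the $\Theta_e$ are endomorphisms of $\widetilde V$.

**Claim.** *A vector $z\in\widetilde V$ vanishes in $M$ if and only if it is killed by every product of $\dim\widetilde V$ of the maps $\Theta_e$.*

In $M$ we have $z=\sum g_e\Theta_ez$, which gives one implication. Conversely, if $z$ vanishes in $M$, then $zA^{-1}$ is a finite series. Since $\psi(g_e)>0$, the series
$$(\Theta_ez)A^{-1}=g_e^{-1}\chi_e(zA^{-1})$$
is zero or has smaller top degree. But $\psi$ is bounded below on the support of $\widetilde VA^{-1}$. So all sufficiently long products kill $z$. The subspaces killed by all products of length $j$ increase with $j$, and they are constant as soon as two consecutive ones agree. This proves the claim.

We can thus compute the kernel of $\widetilde V\to M$. For a general $Z$, a vector $z\in Z$ vanishes in $M$ if and only if all the $\Theta_ez$ lie in this kernel. ∎

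We call an algebra with involution *anisotropic* if $f^*f=0$ implies $f=0$.

**Lemma 4.3.** *There is a procedure which, given a finite-dimensional semisimple $\mathbb Q$-algebra $E$ with involution, halts if and only if $E$ is anisotropic.*

*Proof.* Consider the projective variety of nonzero right ideals $I\subset E$ with $I^*I=0$. It has no rational point exactly when $E$ is anisotropic. Compute its irreducible components over $\mathbb Q$, and search for a place of $\mathbb Q$, one for each component, at which that component has no local point. Local solvability is decidable, by Tarski's theorem and [AK]. If the search succeeds, then $E$ is anisotropic.

Conversely, suppose that there is no rational point. By Morita equivalence and Witt's theorem, the geometric components are disjoint, and each is homogeneous under the identity component of the unitary group of $E$. A component which is geometrically connected satisfies the Hasse principle [Ha], so it has no point at some place. Any other component maps to the spectrum of a number field different from $\mathbb Q$. By Chebotarev's theorem, it has no $\mathbb Q_p$-point for some $p$. ∎

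*Proof of Theorem 4.1.* We run two searches in parallel. The first looks for a factorization (3) with $H_1$ invertible over $\mathbb QG$. By Lemma 2.4, it halts if and only if $B(H)$ is metabolic.

The second runs through all factorizations (3) for which the module $M$ of $B(H_1)$ is nonzero. For each of them, compute $V$ and the $\chi_e$ by Lemma 4.2. Let $\mathcal R$ be the $\mathbb Q$-algebra of operators on $M$ generated by $G$ and the $\chi_e$. By Corollary 2.3, the $\mathcal R$-submodules of $M$ are its link submodules. Also $\operatorname{End}_{\mathcal R}M=\operatorname{End}_{\mathbb QG}M$. We look for:

(a) a finite-dimensional semisimple unital subalgebra $E\subset\operatorname{End}_{\mathbb QG}M$, closed under adjoints and anisotropic;

(b) finitely many elements of $\mathcal R$ which preserve $V'=EV$, and whose restrictions to $V'$ span $\operatorname{End}_E(V')$.

An endomorphism of $M$ is given by a matrix $D$ with $H_1D=D'H_1$ for some $D'$, and its adjoint is then given by $D'^{\,*}$. So these data can be enumerated. By Lemmas 4.2 and 4.3, correct data can be verified in finite time. It remains to show that such data exist if and only if $B(H)$ is not metabolic.

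Suppose that they exist, and let $N\subset M$ be a nonzero link submodule. By Proposition 2.2, $N\cap V'\ne0$. By (b), this subspace is preserved by $\operatorname{End}_E(V')$. The algebra $E$ acts faithfully on $V'$, since $V'$ generates $M$. By the double centralizer theorem, $N\cap V'=fV'$ for some nonzero $f\in E$. Hence $fM\subset N$. If $N$ were isotropic we would have $f^*f=0$, contrary to (a). So $B(H_1)$ is nonzero and anisotropic, and $B(H)$ is not metabolic.

Conversely, suppose that $B(H)$ is not metabolic. A maximal isotropic link submodule gives a factorization (3) with $B(H_1)$ nonzero and anisotropic. Its module $M$ is semisimple of finite length. Take $E=\operatorname{End}_{\mathbb QG}M$.

We check that $E$ is finite-dimensional. Let $N\subset M$ be a simple link submodule, let $f_1,\dots,f_s$ be linearly independent endomorphisms of $N$, and let $0\ne x\in N$. Apply Lemma 2.1 to representatives of $x,f_1x,\dots,f_sx$, and choose $e\in\mathcal E$ with $\chi_ex\ne0$. Since $\operatorname{End}N$ is a division algebra, the vectors
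$$f_i(\chi_ex)=\chi_e(f_ix)\in g_eV$$
are linearly independent. So $s\le\dim V$, as required.

Thus $E$ is finite-dimensional and semisimple. It is anisotropic, because $f^*f=0$ means that $fM$ is isotropic. This gives (a). Every $E$-linear endomorphism of $V'$ extends to $M$. By Jacobson's density theorem, it agrees on $V'$ with an element of $\mathcal R$. This gives (b). ∎

To apply Theorem 4.1 to a link, we need a presentation of $G$. Theorem 1.1 only asserts that one exists.

**Proposition 4.4.** *Given a finite presentation of the group $\pi$ of an $n$-link with $n\ge2$, one can compute a finite presentation of $G=\pi/\gamma_\omega\pi$.*

*Proof.* Enumerate the finite subsets of $\pi$ whose normal closure $\mathcal N_1$ satisfies $\mathcal N_1=[\pi,\mathcal N_1]$. Each gives a finitely presented group $G_1=\pi/\mathcal N_1$ which maps onto $G$. Let $\mathcal N$ be the kernel. By Theorem 1.1(1), one of these groups has $\mathcal N=1$. It is enough to show that $\mathcal N=1$ if and only if the following data exist, since we can search for them.

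(a) A subgroup $U_1\le G_1$ containing a normal subgroup of $G_1$ of $2$-power index.

(b) A presentation $U_1=\langle\Phi,t\mid ta_it^{-1}=b_i,\ 1\le i\le s\rangle$. Here $\Phi$ is a finitely generated free group, and each of the families $(a_i)$ and $(b_i)$ is part of a basis of $\Phi$.

(c) A homomorphism from $U_1$ to an integral unitriangular group, over whose Ore field the $2s$ rows $(da_i,0)$ and $(db_i,b_i-1)$ are independent. Here $d$ denotes the vector of Fox derivatives in $\Phi$.

Condition (c) is checked by Gaussian elimination, common multiples being found by search.

Assume (a) and (b). Then $\mathcal N\subset U_1$, and $\mathcal N$ dies in every quotient of $U_1$ which is residually $2$. Put $U=U_1/\mathcal N$. Let $K_1$ be the kernel of the exponent sum of $t$, and let $K=K_1/\mathcal N$. The group $K_1$ is an amalgam of a line of copies of $\Phi$ along the free factors $\Phi_j=t^j\langle a_i\rangle t^{-j}$, so it is free.

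Let $\mathcal P=\mathcal D_K[t^{\pm1}]$, a skew principal ideal domain with Ore field $\mathcal D_U$. Consider the finitely generated $\mathcal P$-module
$$J=H_1(K_1;\mathcal D_K)=H_1(U_1;\mathcal P).$$
Let $J_{\le j}$ and $J_{\ge j}$ be the subspaces coming from the two sides of $\Phi_j$. By Mayer–Vietoris, their intersection is the finite-dimensional space $J_j=H_1(\Phi_j;\mathcal D_K)$.

The torsion submodule of $J$ is finite-dimensional over $\mathcal D_K$ and invariant under $t$. So it lies in every $J_{\le j}$ and every $J_{\ge j}$, hence in every $J_j$. On the other hand, the spaces $J_0\cap J_j=J_{\le0}\cap J_{\ge j}$ decrease with $j\ge0$. Their stable value is finite-dimensional and preserved by $t^{-1}$, so it is torsion. Therefore
$$\operatorname{tors}J=J_0\cap J_j\subset J_0\cap J_1\quad\text{for large }j.\tag{5}$$
Note also that the rows in (c) are independent over $\mathcal D_K$ exactly when $J_0\cap J_1=0$.

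Suppose that (c) holds as well. Then the rows are independent over $\mathcal D_U$, so $J$ is torsion-free by (5). Hence both maps
$$H_1(\mathcal N;\mathbb Q)=H_1(K_1;\mathbb QK)\longrightarrow J\longrightarrow H_1(U_1;\mathcal D_U)$$
are injective, the first because $K_1$ is free. By Theorem 1.1(1), the $\mathbb QG$-module $H_1(\mathcal N;\mathbb Q)$ is finitely generated and has zero coinvariants. So it is a quotient of a link module, and it has no nonzero $\mathbb QU$-linear map to a vector space over $\mathcal D_U$. Thus $H_1(\mathcal N;\mathbb Q)=0$. Since $\mathcal N$ is free, it is trivial.

Conversely, suppose that $\mathcal N=1$. By a theorem of Linton [Li], every finitely generated free-by-cyclic group has a presentation as in (b). So Theorem 1.1(4) provides (a) and (b). Now $K$ is free, and the presentation in (b) is aspherical.

**Claim.** *The module $J$ is torsion-free.*

Consider the right module $X=H^2(U;\mathbb QU)$. It is the quotient of $\mathbb QU^s$ by the coboundaries. Since $(a_i)$ and $(b_i)$ are parts of bases of $\Phi$, every $2$-cochain of $t$-degree $j$ is cohomologous to one of degree $j+1$, and to one of degree $j-1$. So $X$ is finitely generated over $\mathbb QK$.

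Let $\overline X$ be the image of $X$ in $X\otimes_{\mathbb QK}\mathcal D_K$. It embeds in a vector space over $\mathcal D_K$, so $\operatorname{Tor}_1^{\mathbb QK}(\overline X,\mathcal D_K)=0$. Its free module of relations therefore has finite rank. Thus $\overline X$ has a finite free resolution over $\mathbb QK$.

Lift the action of $t^{-1}$ to a semilinear self-map $\tau$ of this resolution. The cone of $1-\tau t$ is a finite free resolution of $\overline X$ over $\mathbb QU$, and it is acyclic over the Novikov ring. By Corollary 2.3(3), applied to right modules, $\overline X$ is tame. So it has projective dimension at most one, and
$$\operatorname{Hom}_{\mathbb QU}(X,\overline X)=H_2(U;\overline X)=0.$$
Hence $\overline X=0$, that is, $H^2(U;\mathcal P)=0$. The second boundary map of the presentation complex is therefore split injective over $\mathcal P$. Its cokernel is projective and contains $J$, which proves the claim.

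By (5), we have $J_0\cap J_j=0$ when $j$ is a large power of $2$. Replace $U$ by $\langle K,t^j\rangle$, with its splitting over $\Phi_0$ and $\Phi_j$. Then (a) and (b) still hold, and the rows in (c) are independent over $\mathcal D_U$. They remain independent over some torsion-free nilpotent quotient, which gives (c). ∎

*Proof of the main theorem.* If $n$ is even, then $L$ is slice by [IIKM, Theorem F]. Let $n=2q-1\ge3$.

Find a Seifert manifold for each component, and decide from its Seifert matrix whether that component is slice [Le1, Le2, Sh]. If some component is not slice, neither is $L$.

Otherwise, compute $G$ by Proposition 4.4, and search for a filling of $L$ over $G$. One exists by Theorem 3.1. Triangulated PL manifolds with a PL identification of their boundary with $Y_L$ can be enumerated. The remaining conditions, and the matrix $H$, are obtained from the simplicial chain complex and the solution to the word problem in $G$.

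Finally, decide by Theorem 4.1 whether $B(H)$ is metabolic. By Theorem 3.1, this decides whether $L$ is slice. ∎

We end with a remark on concordance. Two disc links $D_0,D_1$ in the sense of [LD] are concordant exactly when the link $D_0\cup-D_1$ is slice. So concordance of disc links is decidable for $n\ge2$. Concordance classes of spherical links have no natural group structure, and our argument does not answer the following question.

**Question.** Is there an algorithm which decides whether two links of odd dimension $n\ge3$ are concordant?
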